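\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ci}{\mathcal C_\infty}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quenched versus annealed large deviations on percolation clusters]{Quenched versus annealed large deviations for simple random walk on supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the quenched and annealed large deviation rate functions of the simple random walk on the infinite cluster of Bernoulli bond percolation on $\Z^d$, for every $p\in(p_c,1)$. For $d\ge4$ the two functions coincide near the origin. There the quenched rate function is strictly convex, it is real analytic away from the origin, its curvature at the origin is the inverse diffusion constant, and its variational formula has optimizers. For $d=2,3$ the two functions differ at every non-zero velocity in the interior of the unit $\ell^1$ ball.

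No smallness of the disorder is assumed. In high dimensions the small parameter is supplied by homogenization, through an expansion of the transition operator around a Gaussian kernel. In low dimensions we exploit the fact that dangling edges act on a tilted walk as an independent killing potential.
\end{abstract}
\maketitle

\section{Motivation, introduction and the model}

The simple random walk on a supercritical percolation cluster satisfies a quenched large deviation principle (LDP). Kubota \cite{Ku} proved this by subadditivity. Berger, Mukherjee and Okamura \cite{BMO} proved it at the level of empirical measures and obtained a variational formula for the rate function $I_q$ of the velocity. These results show that $I_q$ exists and is convex, but they say little about its shape. To our knowledge it was not known whether $I_q$ is smooth or strictly convex near the origin, or whether the variational problem has a solution there.

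A central question for any such model is whether $I_q$ equals the annealed rate function $I_a$, that is, whether an atypical environment makes an atypical velocity exponentially more likely. For uniformly elliptic i.i.d.\ environments in $d\ge4$, Yilmaz \cite{Yi} proved equality on certain open sets of velocities for walks satisfying the ballisticity condition (T). Bazaes, Mukherjee, Ram\'irez and Saglietti \cite{BMRS} proved it at low disorder, on compact sets that avoid the origin. In $d=2,3$, Yilmaz and Zeitouni \cite{YZ} gave a class of non-nestling walks with small disorder for which the rate functions differ. For random potentials, the Lyapunov exponents agree at weak disorder in $d\ge4$ \cite{Fl,Zy1,IV} and differ along the coordinate axes in $d=2,3$ \cite{Zy2}.

The walk on a percolation cluster lies outside all these settings. It is not elliptic, it is not ballistic, and its disorder is not small, least of all when $p$ is close to $p_c$. The aim of this article is to show that, in the whole supercritical phase, dimension alone decides whether $I_q=I_a$ near the origin.

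\subsection{The percolation model and the walk}
Throughout, $d\ge2$ and $p_c(d)<p<1$. Under $\P$ the edges of $\Z^d$ are open independently with probability $p$. We write $\omega$ for the configuration, $\tau_x$ for the shifts, $\Ci$ for the infinite cluster, $\P_0=\P(\cdot\mid0\in\Ci)$, and $D_y$ for the number of open edges at $y$. Under $P_y^\omega$ the walk $(X_n)$ starts at $y$ and at each step crosses a uniformly chosen open edge. At an isolated vertex it stays put. We set
\[
\pi(\omega,e)=P_0^\omega(X_1=e),\qquad M_n(\theta)=E_0^\omega\big[e^{\theta\cdot X_n}\big],\quad\theta\in\R^d .
\]

\subsection{Known facts that we use}
Put $a=\E[D_0;0\in\Ci]$.

\smallskip\noindent\textbf{(P1)} There is $\sigma^2>0$ such that, if $\varphi$ is the centred Gaussian density with covariance $\sigma^2\mathrm{Id}$, then $\P_0$-a.s.
\[
\sup_y\Big|n^{d/2}D_y^{-1}P_0^\omega(X_n=y)-2a^{-1}\varphi(y/\sqrt n)\Big|\to0 .
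\]
The supremum is over $y\in\Ci$ with the parity of $n$ \cite[Theorem 1.1]{BH}. Moreover $\sup_yP^\omega_0(X_n=y)\le Cn^{-d/2}$ for $n\ge T(\omega)$, where $T$ has a stretched exponential tail under $\P_0$. See \cite{Ba}, and \cite[Theorem 2.2 and Section 5]{BH} for discrete time.

\smallskip\noindent\textbf{(P2)} The probability that the cluster of $0$ is finite with diameter at least $n$ is at most $Ce^{-cn}$. Also, an orthant of $\Z^d$ a.s.\ contains an infinite open path \cite[Theorems 8.18, 8.21 and 7.2]{Gr}.

\smallskip\noindent\textbf{(P3)} For $\P_0$-a.e.\ $\omega$, the laws of $X_n/n$ under $P_0^\omega$ satisfy an LDP with a deterministic convex rate function $I_q$ \cite{Ku,BMO}. Hence $\Lambda_q(\theta)=\lim\frac1n\log M_n(\theta)$ exists $\P_0$-a.s., and $I_q$ is the Legendre transform $\Lambda_q^*$.

\section{Main results}

\subsection{The variational formula}
Let $\mathcal E$ be the set of pairs $(\tilde\pi,\phi)$ with two properties. First, $\tilde\pi(\omega,\cdot)$ is a probability vector with the same support as $\pi(\omega,\cdot)$. Second, $\phi\,d\P_0$ is an invariant probability for the chain that moves from $\omega$ to $\tau_e\omega$ with probability $\tilde\pi(\omega,e)$. The velocity and entropy of such a pair are
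\[
\mathsf v=\E_0\Big[\phi\sum_e\tilde\pi(\cdot,e)\,e\Big],\qquad
\mathfrak I=\E_0\Big[\phi\sum_e\tilde\pi(\cdot,e)\log\frac{\tilde\pi(\cdot,e)}{\pi(\cdot,e)}\Big].
\]
By \cite[Theorem 2.3]{BMO},
\begin{equation}\label{var}
\Lambda_q(\theta)=\sup_{\mathcal E}\{\theta\cdot\mathsf v-\mathfrak I\}.
\end{equation}

\subsection{Main results: the role of the dimension}
We first construct the annealed rate function.

\begin{theorem}[Annealed LDP]\label{thmA}
Let $d\ge2$. The limit $\Lambda_a(\theta)=\lim\frac1n\log\E_0M_n(\theta)$ exists. It is real analytic on $\R^d\setminus\{0\}$ and $C^2$ on $\R^d$, with $\nabla\Lambda_a(0)=0$ and $\nabla^2\Lambda_a(0)=\sigma^2\mathrm{Id}$. Under $\P_0\otimes P_0^\omega$ the laws of $X_n/n$ satisfy an LDP with rate function $I_a=\Lambda_a^*$, which is finite exactly on $\{|v|_1\le1\}$.
\end{theorem}

The next two theorems are the main results.

\begin{theorem}[Equality in dimensions four and higher]\label{thmB}
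Let $d\ge4$ and $p_c<p<1$. There are $\theta_0,v_0>0$ such that
\[
\Lambda_q(\theta)=\Lambda_a(\theta)\ \text{ for }|\theta|<\theta_0,\qquad I_q(v)=I_a(v)\ \text{ for }|v|<v_0 .
\]
On $\{|v|<v_0\}$ the function $I_q$ is $C^2$ and strictly convex, it is real analytic away from $0$, and $\nabla^2I_q(0)=\sigma^{-2}\mathrm{Id}$. The equality does not extend to all velocities: $I_a(v)<I_q(v)$ for some $v$ with $|v|_1<1$.
\end{theorem}

\begin{theorem}[Strict inequality in dimensions two and three]\label{thmC}
Let $d\in\{2,3\}$ and $p_c<p<1$. Then $\Lambda_q(\theta)<\Lambda_a(\theta)$ for every $\theta\ne0$, and $I_a(v)<I_q(v)$ whenever $0<|v|_1<1$.
\end{theorem}

In high dimensions we can also solve \eqref{var}.

\begin{cor}[Optimizers]\label{corD}
Let $d\ge4$ and $0<|\theta|<\theta_0$. There is a $\P_0$-a.s.\ positive $\Psi_\theta\in L^2(\P_0)$ with
\begin{equation}\label{eigen}
\sum_e\pi(\omega,e)e^{\theta\cdot e}\Psi_\theta(\tau_e\omega)=e^{\Lambda_q(\theta)}\Psi_\theta(\omega).
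\end{equation}
The supremum in \eqref{var} is attained by
\[
\tilde\pi(\omega,e)=\pi(\omega,e)e^{\theta\cdot e-\Lambda_q(\theta)}\frac{\Psi_\theta(\tau_e\omega)}{\Psi_\theta(\omega)},\qquad\phi\propto D_0\Psi_\theta\Psi_{-\theta}.
\]
This pair has velocity $v=\nabla\Lambda_q(\theta)$ and entropy $I_q(v)$.
\end{cor}

\begin{remark}
We do not determine the full set on which $I_q=I_a$ for $d\ge4$, nor the regularity of $I_q$ for $d\le3$. Independence of distant edges is essential below, so the long-range correlated models of \cite{BMO} are not covered.
\end{remark}

\subsection{Earlier techniques and comparison with our method}
The known proofs of equality bound a second moment, using either weak disorder or the regeneration times of a ballistic walk. We have neither. Our small parameter is the homogenization error at times of order $|\theta|^{-2}$, the scale that also governs the Einstein relation \cite{GMP}. This error is small only in probability, and the walk may return many times to a place where it is large.

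We therefore work with operator norms on $\ell^2$. There Carne's formula \cite{Ca} gives bounds valid in \emph{every} configuration, and these make repeated returns harmless. The result is a renewal equation with a signed kernel, in the spirit of the expansion for ballistic self-interacting walks in \cite{HH}. The second moment is then treated by centring the renewal pieces, an idea of Sinai \cite{Si} also used in \cite{IV}. Only the qualitative limit theorem (P1) is needed.

For Theorem \ref{thmC} we use fractional moments and a change of measure with a quadratic statistic. This is the method of Lacoin \cite{La}, adapted to undirected walks in \cite{YZ,Zy2}. It requires a renewal structure with exponential tails. Ours uses a prescribed local pattern of edges, as in \cite{Sz}, and the tail bound is a mass gap estimate of the kind proved in \cite{CC,Fl}. The method also requires a local observable that is correlated with the tilted path, and the corresponding correlation condition is what restricts \cite{YZ} to a special class of walks. We show that dangling edges provide such an observable for every $\theta\neq0$.

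Section \ref{sec3} treats small $\theta$. Section \ref{sec4} builds the renewal structure for all $\theta$, and Section \ref{sec5} proves the strict inequality. Section \ref{sec6} collects the proofs of the main results.

\section{Small tilts: an expansion around the homogenized walk}\label{sec3}

Define the convex function
\[
\lambda(\theta)=\limsup_{n\to\infty}\tfrac1n\log\E M_n(\theta).
\]

\begin{prop}\label{small}
\emph{(i)} For $d\ge2$, $\lambda$ is real analytic in a punctured neighbourhood of $0$. As $\theta\to0$, we have $\lambda(\theta)\sim\sigma^2|\theta|^2/2$, $\nabla\lambda(\theta)\to0$ and $\nabla^2\lambda(\theta)\to\sigma^2\mathrm{Id}$.

\emph{(ii)} Let $d\ge4$, let $\theta\neq0$ be small, and put $A_t=\sum_ne^{-tn}M_n(\theta)$. As $t\downarrow\lambda(\theta)$, the variables $(t-\lambda(\theta))A_t$ are bounded in $L^2(\P)$ and their means are bounded away from zero.
\end{prop}

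By (i) and convexity, $\lambda(\theta)>0$ for every $\theta\ne0$.

\subsection{Cells, blocks and homogenization}
Fix a large number $\beta_0$. Given a small $\theta\ne0$, choose an even integer $s$ with $\beta:=s^2|\theta|\in[\beta_0,2\beta_0]$, and put
\[
N=s^4,\qquad\ell=\theta/|\theta|,\qquad\alpha=\sigma^2\beta/2 .
\]
In this section $c,C$ depend only on $d$ and $p$, and $\eta$ denotes a quantity $e^{-c\beta^2}$ whose constant $c$ may change. Every assertion is made for $\beta_0$ large, and then for $s$ large in terms of $\beta_0$.

Let $\Gamma=s^{-1}\Z^d$. For $x\in\Gamma$, the \emph{cell} $Q_x$ is the set of vertices of even parity in $s^2x+[0,s)^d$. Distances between vertices or edges are measured in units of $s^2$, so that $Q_x$ lies within $O(1/s)$ of $x$. The \emph{level} of a point is $h(x)=\ell\cdot x$, and the level of an edge is that of its midpoint. For $b\in\Z^d$, the \emph{block} $b$ is the set $\Gamma\cap(b+[0,1)^d)$, or the union of the corresponding cells, and $1_b$ is the projection onto it. Matrices act on row vectors, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm.

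Let $S(y,y')=(D_yD_{y'})^{-1/2}$ if $yy'$ is an open edge, and $S(y,y')=0$ otherwise. Then $\|S\|\le1$, and $S^n(y,y')=(D_y/D_{y'})^{1/2}P_y^\omega(X_n=y')$ for non-isolated vertices. Even powers of $S$ will be restricted to the even vertices.

Let $\chi_y$ be the indicator that the cluster of $y$ has diameter at least $s$ lattice steps, and let $\psi_y=\chi_y\sqrt{D_y}$. Multiplication by $\chi$ commutes with $S$, and $\chi_y$ is determined by the edges within distance $O(1/s)$ of $y$. Let $j_x$ be $\psi1_{Q_x}$ normalized in $\ell^2$. If this vector vanishes, normalize $1_{Q_x}$ instead. The matrix $J(y,x)=j_x(y)$ satisfies $J^*J=\mathrm{Id}$. Finally put $\Phi(x,x')=s^{-d}\varphi(x'-x)$ on $\Gamma$.

\begin{lemma}\label{homog}
For any two blocks, $\|1_b(S^N\chi-J\Phi J^*)1_{b'}\|\to0$ in probability as $s\to\infty$.
\end{lemma}

\begin{proof}
By (P1), the variable $\sup_{n,y}n^{d/2}P_0^\omega(X_n=y)$ has all moments under $\P_0$. By (P2), $\chi_y=1_{\{y\in\Ci\}}$ outside an event of probability $Ce^{-cs}$. Thus (P1), dominated convergence and stationarity give
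\[
\sup_{x,x'}\ \sup_{y\in Q_x,\,y'\in Q_{x'}}\E\Big|s^{2d}(S^N\chi)(y,y')-2a^{-1}\psi_y\psi_{y'}\varphi(x'-x)\Big|^2\to0 .
\]
A block has $s^{2d}/2$ vertices. Hence, between $b$ and $b'$, the difference of $S^N\chi$ and $Jm\Phi mJ^*$ tends to zero in Hilbert--Schmidt norm, in probability. Here $m$ is multiplication by $m_x=\|\psi1_{Q_x}\|(as^d/2)^{-1/2}$. The variables $m_x$ are bounded and identically distributed, and they tend to $1$ in probability by the ergodic theorem. So the expected squared Hilbert--Schmidt norm of $1_b(m\Phi m-\Phi)1_{b'}$ tends to zero as well.
\end{proof}

\subsection{Splitting the transition operator}
Let $\Theta$ be multiplication by $e^{\beta h(x)}$ on the cell $Q_x$, and set
\[
K=e^{-\sigma^2\beta^2/2}\,\Theta^{-1}S^N\chi\,\Theta .
\]
The same operation turns $\Phi$ into $\Phi'(x,x')=s^{-d}\varphi(x'-x-2\alpha\ell)$. The main part of $K$ is
\[
K_0=JkJ^*,\qquad k(x,x')=\Phi'(x,x')\,1\{|x'-x-2\alpha\ell|\le\alpha\}.
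\]
A step of $k$ raises the level by at least $\alpha$ and has length at most $3\alpha$.

Carne's formula \cite{Ca} reads $S^N=\sum_mq_mT_m(S)$. Here $T_m$ is the Chebyshev polynomial, and $q_m$ is the probability that a simple random walk on $\Z$ is at distance $m$ from its start after $N$ steps. Only even $m$ occur, $\|T_m(S)\|\le1$, and $\sum_{m\ge ts^2}q_m\le2e^{-t^2/2}$.

Fix an integer $r_0\ge5$ such that $(r-2)^2/2\ge(2\sigma^{-2}+1)r$ for all $r>r_0$. For $r>r_0$, define $K_r$ like $K$, keeping only the terms of Carne's sum with $(r-2)\alpha s^2<m\le(r-1)\alpha s^2$. Put
\[
K_{r_0}=K-K_0-\sum_{r>r_0}K_r .
\]
We call $0,r_0,r_0+1,\dots$ the \emph{letters}. For $r\ge r_0$, the rows of $K_r$ in $Q_x$ are supported within distance $r\alpha$ of $x$. These rows, and the vectors $j_{x'}$ of the cells they reach, depend only on the edges within that distance.

\begin{lemma}\label{letters}
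In every configuration, and for all blocks $b,b'$:
\begin{itemize}
\item[(a)] $\|\Theta K_r\Theta^{-1}\|\le Ce^{-c\beta^2\max(r,1)}$ for every letter $r$;
\item[(b)] $\|1_bK_r1_{b'}\|\le Ce^{-c\beta^2r}$ for $r\ne r_0$, and $\|1_bK_{r_0}1_{b'}\|\le e^{C\beta^2}$.
\end{itemize}
Call $b$ \emph{good} if the first bound in \emph{(b)} also holds for $r=r_0$ and all $b'$, and \emph{bad} otherwise. For suitable $c$, we have $\P(b\text{ is bad})\to0$ as $s\to\infty$, uniformly in $\ell$ and $\beta\in[\beta_0,2\beta_0]$.
\end{lemma}

\begin{proof}
For $r=0$ and $r=r_0$, (a) comes from the prefactor $e^{-\sigma^2\beta^2/2}$. For $r>r_0$ the norm in (a) is at most $2e^{-(r-2)^2\alpha^2/2}$. For $r\ge r_0$, conjugation by $\Theta$ costs at most $e^{\beta r\alpha}=e^{2r\alpha^2/\sigma^2}$ between blocks connected by $K_r$. With the choice of $r_0$ and the bound $\|k\|\le C$, this gives (b). For the last claim write
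\[
K_{r_0}=(K-J\Phi'J^*)+J(\Phi'-k)J^*-\sum_{r>r_0}K_r .
\]
Only $(C\beta)^d$ blocks $b'$ matter. Between $b$ and $b'$, the first term tends to zero in probability by Lemma \ref{homog}. The second has norm at most $\sup_{|x|>\alpha}\varphi(x)$, and the third is bounded by (b).
\end{proof}

\subsection{Words and cut times}
For a word $w=(r_1,\dots,r_n)$ put
\[
F_w=J^*K_{r_1}\cdots K_{r_n}J,\qquad|w|=n,\qquad\rho(w)=\sum_ir_i .
\]
Give the letter $0$ the score $1$ and a letter $r\ge r_0$ the score $-3r$. Let $\Sigma_t$ be the total score of the first $t$ letters. Call $t\in\{0,\dots,n\}$ a \emph{cut time} if $\Sigma_i\le\Sigma_t\le\Sigma_{i'}$ whenever $i\le t\le i'$. The letters next to a cut time are $0$. Since $K_0=K_0JJ^*$, the matrix $F_w$ factorizes at cut times.

A word is \emph{elementary} if it has no cut time strictly between $0$ and $n$. An elementary word with $\rho=\rho(w)\ge1$ satisfies
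\begin{equation}\label{length}
|w|\le9\rho .
\end{equation}
Indeed, suppose $\Sigma_t$ is below its running maximum and $t<n$. The next letter is either non-zero, which happens at most $\rho$ times, or it reduces the deficit by one, which happens at most $3\rho$ times. By symmetry, at most $4\rho$ times $t>0$ have $\Sigma_t>\min_{i\ge t}\Sigma_i$. So $n-1\le8\rho$.

Let $\mathsf F,\mathsf L,\mathsf R,\mathsf N$ be the sums of $z^{|w|}F_w$ over the non-empty elementary words whose set of cut times is $\{0,n\}$, $\{n\}$, $\{0\}$, $\emptyset$, respectively. We add the identity, which represents the empty word, to $\mathsf L$ and $\mathsf R$. The only non-empty elementary word with $\rho=0$ is $(0)$, and it contributes $zk$ to $\mathsf F$. Cutting words at their cut times gives, for small $|z|$,
\begin{equation}\label{ren}
\sum_{n\ge0}z^nJ^*K^nJ=\mathsf N+\mathsf L(1-\mathsf F)^{-1}\mathsf R .
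\end{equation}

Expand $F_w(x,x')$ over the intermediate cells $x=x_0,\dots,x_n=x'$. Since $\|j_x\|=1$, each term depends only on the edges within distance $r_i\alpha$ of $x_{i-1}$, for those $i$ with $r_i\ne0$. Each letter raises the level by at least $\alpha$ times its score.

If $0$ is a cut time and $r_i\ne0$, then $\Sigma_{i-1}\ge3r_i$, so $h(x_{i-1})\ge h(x)+3r_i\alpha$. If $n$ is a cut time and $r_i\neq0$, then $\Sigma_n-\Sigma_i\ge3r_i$, so $h(x_{i-1})\le h(x')-2r_i\alpha$. This proves the following.

\smallskip\noindent\textbf{Locality.} If $0$ is a cut time, $F_w(x,x')$ depends only on edges of level at least $h(x)+\alpha$. If $n$ is a cut time, it depends only on edges of level at most $h(x')-\alpha$. In either case it vanishes unless $h(x')\ge h(x)$. For elementary $w$ with $\rho\ge1$, the row $F_w(x,\cdot)$ is supported within distance $C\beta\rho$ of $x$, and it depends only on the edges within that distance.

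\smallskip
In particular, the factors in each term of \eqref{ren} are independent. The following estimate is the heart of the argument.

\begin{lemma}\label{key}
For every elementary word with $\rho=\rho(w)\ge1$ and every block $b$,
\[
\sum_{b'}\big(\E\|1_bF_w1_{b'}\|^2\big)^{1/2}\le e^{-c\beta^2\rho}.
\]
\end{lemma}

\begin{proof}
Insert block projections between the letters. By \eqref{length}, at most $(C\beta)^{C\rho}$ sequences $b=b_0,b_1,\dots,b_n$ contribute. Fix one, and let $\nu$ be the number of \emph{distinct} bad blocks among $b_0,\dots,b_{n-1}$.

Let $t_1$ be the first time at a bad block, and let $t_1'\le n-1$ be the last time at that same block. Let $t_2>t_1'$ be the next time at a bad block, and continue in this way. This produces at most $\nu$ loops $[t_i,t_i']$.

A loop begins and ends in the same block. So the conjugation by $\Theta$ can be removed from the whole loop at a cost of $e^{\beta\sqrt d}$, and Lemma \ref{letters}(a) then applies to each of its steps. The step that follows a loop is bounded by Lemma \ref{letters}(b). Every other step starts from a good block. Therefore
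\[
\|1_{b_0}K_{r_1}1_{b_1}\cdots K_{r_n}1_{b_n}\|\le C^n\,e^{C\beta^2\nu}\,e^{-c\beta^2\rho}.
\]

Whether a block is bad depends on the edges within distance $C\beta$ of it. Split the blocks into $q\le(C\beta)^d$ classes such that these events are independent within each class. H\"older's inequality gives
\[
\E e^{2C\beta^2\nu}\le\big(1+\P(b\text{ is bad})e^{2C\beta^2q}\big)^n\le2^n
\]
for large $s$. By \eqref{length}, the factors $C^n$ and $(C\beta)^{C\rho}$ are absorbed by $e^{-c\beta^2\rho}$.
\end{proof}

There are at most $C^\rho$ elementary words with $\rho(w)=\rho$. So the bound of Lemma \ref{key} can be summed over all of them, even with weights $2^{|w|}e^{C\beta\rho(w)}$, and the sum is at most $\eta$.

\subsection{The first moment}
The law of our matrices is invariant under shifts of $\Gamma$. Write $\widehat A(\xi)=\sum_x\E A(0,x)e^{i\xi\cdot x}$. Testing $\E F_w$ against plane waves restricted to blocks gives
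\[
|\widehat F_w(\xi)|\le e^{C\beta\rho(w)}\sum_{b'}\|1_b\,\E F_w\,1_{b'}\|\qquad\text{for }|\mathrm{Im}\,\xi|\le1 .
\]
Hence, for $|z|\le2$ and $|\mathrm{Im}\,\xi|\le1$,
\begin{equation}\label{symbols}
\widehat{\mathsf F}(z,\xi)=z\widehat k(\xi)+O(\eta),\qquad\widehat{\mathsf L},\widehat{\mathsf R}=1+O(\eta),\qquad\widehat{\mathsf N}=O(\eta),
\end{equation}
and all these functions are analytic.

Let $\zeta\in\mathbb C^d$ with $|\zeta|\le c/\beta$. Then $\widehat k(-i\zeta)=\exp(\sigma^2\beta\,\ell\cdot\zeta+\sigma^2\zeta\cdot\zeta/2)+O(\eta)$, which is within $1/4$ of $1$. By Rouch\'e's theorem, $1-\widehat{\mathsf F}(\cdot,-i\zeta)$ has exactly one zero $z(\zeta)$ in $|z|<2$. It is analytic in $\zeta$, real for real $\zeta$, and
\begin{equation}\label{root}
\tfrac12\sigma^2\beta^2-\log z(\zeta)=\tfrac12\sigma^2(\beta\ell+\zeta)\cdot(\beta\ell+\zeta)+O(\eta).
\end{equation}

For real $\zeta$ put $Z_n(\zeta)=\sum_x(J^*K^nJ)(0,x)e^{\zeta\cdot x}\ge0$. By \eqref{ren} and independence, $\sum_nz^n\E Z_n(\zeta)$ equals $\widehat{\mathsf N}+\widehat{\mathsf L}\widehat{\mathsf R}/(1-\widehat{\mathsf F})$ evaluated at $\xi=-i\zeta$. Its only singularity in $|z|<2$ is a simple pole at $z(\zeta)$. Thus
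\begin{equation}\label{mean}
\E Z_n(\zeta)\sim\mathrm{const}\cdot z(\zeta)^{-n}.
\end{equation}
On the other hand, $j_x$ is bounded above and below on $Q_x\cap\{\chi=1\}$. So, for $n\ge1$ and with constants depending only on $\theta$,
\begin{equation}\label{compare}
Z_n(\zeta)\asymp e^{-n\sigma^2\beta^2/2}\sum_{y\in Q_0}\chi_y\,M_{nN}(\theta+\zeta/s^2)\circ\tau_y .
\end{equation}
On $\{\chi_0=0\}$ the sequence $M_n$ is bounded by a constant, and the ratio $M_{n+1}/M_n$ is always bounded above and below. It follows that $N\lambda(\theta+\zeta/s^2)$ equals the left side of \eqref{root}.

This proves analyticity. By Cauchy's estimates,
\[
\lambda(\theta)=\tfrac12\sigma^2|\theta|^2(1+O(\eta)),\qquad\nabla\lambda(\theta)=O(|\theta|),\qquad\nabla^2\lambda(\theta)=\sigma^2\mathrm{Id}+O(\beta^2\eta).
\]
Since $\beta_0$ can be taken arbitrarily large as $\theta\to0$, Proposition \ref{small}(i) follows.

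\subsection{The second moment}
Now let $d\ge4$, $\zeta=0$ and $z_*=z(0)$. For $z\in[0,z_*)$ we have $\widehat{\mathsf F}(z,0)<1$.

\begin{lemma}\label{bubble}
For $z\in[0,z_*)$ the operator $\mathsf G=(1-\E\mathsf F)^{-1}$ is bounded on $\ell^2(\Gamma)$. If $v$ is supported in one block, then $\|v\mathsf G\|\le C\beta^2\|v\|$.
\end{lemma}

\begin{proof}
For $z\le1/2$ this is clear from \eqref{symbols}. Let $z>1/2$ and $\xi\in[-\pi s,\pi s]^d$. Since $k(0,\cdot)\ge cs^{-d}$ on a unit cube, $\mathrm{Re}(\widehat k(0)-\widehat k(\xi))\ge c\min(1,|\xi|^2)$. The real part of the error term in $\widehat{\mathsf F}$ is even in $\xi$. By Cauchy's estimates it differs from its value at $0$ by at most $C\eta\min(1,|\xi|^2)$. Hence
\[
\mathrm{Re}\big(1-\widehat{\mathsf F}(z,\xi)\big)\ge1-\widehat{\mathsf F}(z,0)+c\min(1,|\xi|^2),
\]
and $\mathsf G$ is bounded. Also $\mathrm{Im}\,\widehat{\mathsf F}(z,\xi)=\mathbf m\cdot\xi+O(\beta^2|\xi|^2)$ for a vector $\mathbf m$ with $|\mathbf m|\ge1$. Therefore
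\[
|1-\widehat{\mathsf F}(z,\xi)|\ge c\beta^{-2}\big(|\xi|^2+|\mathbf m\cdot\xi|\big)\qquad\text{for }|\xi|\le1 .
\]
A block has $s^d$ points of $\Gamma$, so $|\widehat v|^2\le s^d\|v\|^2$. Plancherel's identity gives
\[
\|v\mathsf G\|^2\le C\|v\|^2+C\beta^4\|v\|^2\int_{|\xi|\le1}\frac{d\xi}{(|\xi|^2+|\xi_1|)^2}.
\]
Integrating over $\xi_1$ leaves the integral of $C|\xi'|^{-2}$ over the unit ball of $\R^{d-1}$. This is finite because $d\ge4$.
\end{proof}

Let $\mathcal H$ be the space of $u\in L^2(\P;\ell^2(\Gamma))$ such that $u(x)$ depends only on edges of level at most $h(x)-\alpha$. Write $A^\circ=A-\E A$.

\begin{lemma}\label{orth}
Let $T$ be a deterministic linear map into a Hilbert space, with $\|vT\|\le B\|v\|$ whenever $v$ is supported in one block. For $u\in\mathcal H$, $|z|\le2$ and $\mathsf A\in\{\mathsf F,\mathsf R\}$, the sum $u\mathsf A^\circ T=\sum_bu1_b\mathsf A^\circ T$ converges in $L^2$ and has norm at most $\eta B\|u\|_{\mathcal H}$.
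\end{lemma}

\begin{proof}
Words with $\rho=0$ are deterministic and do not contribute. Fix a word $w$ of $\mathsf A$ with $\rho\ge1$, and put $U_b=u1_bF_w^\circ T$. By locality, $u1_b$ depends on edges below level $h(b)$ and $1_bF_w^\circ$ on edges above it. Lemma \ref{key} gives $\|U_b\|_{L^2}\le2Be^{-c\beta^2\rho}\|u1_b\|_{L^2}$.

Suppose $|b-b'|>C\beta\rho$ and $h(b)\ge h(b')$. Then the centred matrix $1_bF_w^\circ$ is independent of the triple $(u1_b,u1_{b'},1_{b'}F_w^\circ)$, so $U_b$ and $U_{b'}$ are orthogonal. Hence
\[
\Big\|\sum_bU_b\Big\|_{L^2}^2\le(C\beta\rho)^d\sum_b\|U_b\|_{L^2}^2 .
\]
Now sum over $w$ with the triangle inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}(ii)]
The operator $\mathsf G$ is analytic in $z$ in a connected complex neighbourhood of $[0,z_*)$. Its entries $\mathsf G(x,x')$ with $h(x')<h(x)$ vanish for small $z$, and hence for all these $z$. So $\mathcal Mu=u\mathsf F^\circ\mathsf G$ defines an analytic family of bounded operators on $\mathcal H$. By Lemmas \ref{bubble} and \ref{orth}, $\|\mathcal M\|\le C\beta^2\eta\le1/2$ for $z\in[0,z_*)$.

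Let $\delta_0$ be the unit vector at $0\in\Gamma$. By Lemmas \ref{key} and \ref{bubble}, $\delta_0\mathsf L\mathsf G$ lies in $\mathcal H$ and has norm at most $C\beta^2$. Thus
\[
u=(1-\mathcal M)^{-1}(\delta_0\mathsf L\mathsf G)
\]
is analytic near $[0,z_*)$ and bounded in $\mathcal H$ on this interval. It solves $u=(\delta_0\mathsf L+u\mathsf F^\circ)\mathsf G$. For small $z$ it therefore equals $\delta_0\mathsf L(1-\mathsf F)^{-1}$.

Let $\one$ be the column vector of ones. For small $z$, \eqref{ren} gives
\begin{equation}\label{final}
\sum_nz^nZ_n(0)=\delta_0\mathsf N\one+u\mathsf R^\circ\one+\frac{\widehat{\mathsf R}(z,0)}{1-\widehat{\mathsf F}(z,0)}\big(\delta_0\mathsf L\one+u\mathsf F^\circ\one\big).
\end{equation}
Apply Lemma \ref{orth} with $T=\one$ and $B=s^{d/2}$. It shows that the right side is an $L^2(\P)$-valued analytic function near $[0,z_*)$, with norm at most $C_\theta/(z_*-z)$ on this interval. By \eqref{mean}, the left side is an $L^1(\P)$-valued analytic function in $|z|<z_*$. So \eqref{final} holds on $[0,z_*)$.

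Take $z=e^{\sigma^2\beta^2/2-tN}$, so that $z_*-z\asymp t-\lambda(\theta)$. The $L^2$ bound on $A_t$ now follows from \eqref{compare}. The lower bound on $\E A_t$ follows from \eqref{mean}, \eqref{compare} and stationarity.
\end{proof}

\section{A renewal structure for every tilt}\label{sec4}

Let $d\ge2$, fix any $\theta\ne0$, and put $\lambda=\lambda(\theta)>0$. From now on we use lattice units, and constants may depend on $\theta$. As before, $\ell=\theta/|\theta|$ and $h(x)=\ell\cdot x$. By symmetry we may assume $\ell_1\ge\dots\ge\ell_d\ge0$. Put $\kappa=10d$, so that $\kappa\ell_1\ge10\sqrt d$.

A path $\gamma$ of duration $|\gamma|=n$ has \emph{weight}
\[
W(\gamma)=e^{\theta\cdot(\gamma_n-\gamma_0)-\lambda n}P^\omega_{\gamma_0}(X_i=\gamma_i\text{ for all }i\le n).
\]
The \emph{mass} of a family of paths, which may depend on $\omega$, is the expectation of its total weight. We only consider paths of positive weight.

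\subsection{Dangling edges and junctions}
Call a vertex $y$ \emph{active} if the edges $\{y,y\pm e_1\}$ are open and all edges at $y+e_2$ other than $\{y,y+e_2\}$ are closed. We then call $y+e_2$ a \emph{tip} and $\{y,y+e_2\}$ a \emph{switch}.

Flipping the switch of $y$ does not change the active set. Indeed, this edge enters only the condition for $y-e_2$, and that vertex is inactive because $y$ has open edges in direction $e_1$. Hence, given the active set and all other edges, the switches are independent Bernoulli($p$) variables.

For $x\in\Z^d$ put $x^*=x+(\kappa+1)e_1$. Let $\mathcal J_x$ be the event that $x^*$ is active and all edges inside the box $x+[-\kappa,\kappa]\times[-1,1]^{d-1}$ are open. This event prescribes the states of finitely many edges, has positive probability, and is unaffected by flipping switches. A path has a \emph{junction} at $x$ if:
\begin{itemize}
\item $\mathcal J_x$ occurs, and the path traverses the straight segment from $x-\kappa e_1$ to $x^*$;
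\item all earlier vertices that are not tips have level at most $h(x-\kappa e_1)$;
\item all later vertices that are not tips have level at least $h(x^*)$.
\end{itemize}
Visited tips satisfy the same level bounds up to an error of $1$. The segments of two junctions cannot overlap, since the box of the later one would contain the tip of the earlier one. So the levels of successive junctions increase by at least $(2\kappa+1)\ell_1$.

Write $\mathcal J_x=\mathcal J_x^-\cap\mathcal J_x^+$, where $\mathcal J_x^-$ concerns the prescribed edges of level less than $h(x)$. On $\mathcal J_x$, each step from $x+ie_1$ with $|i|<\kappa$ has probability $1/(2d)$. For a path with a junction at $x$, every other step probability and every other junction condition involves edges on one side of level $h(x)$ only. Hence the total weight of the paths from $0$ whose junctions are exactly $x_0,\dots,x_k$ has the form
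\begin{equation}\label{pieces}
\mathsf l(x_0)\,\mathsf f(x_0,x_1)\cdots\mathsf f(x_{k-1},x_k)\,\mathsf r(x_k).
\end{equation}
Here $\mathsf l(x)$ depends on the edges of level less than $h(x)$, $\mathsf f(x,x')$ on those with level in $[h(x),h(x'))$, and $\mathsf r(x)$ on those of level at least $h(x)$. Each factor includes the indicators of the adjacent half patterns. The functions $\mathsf f$ and $\mathsf r$ are translation covariant. We call the paths counted by $\mathsf f$ \emph{pieces}.

Let $\hat{\mathsf l},\hat{\mathsf f},\hat{\mathsf r}>0$ be the total masses of the three kinds of factor, and let $\hat{\mathsf n}$ be the mass of the paths from $0$ without junctions. We regard these as functions of parameters $(\theta',\lambda')$ in $W$, with the junctions held fixed. Then
\begin{equation}\label{ren2}
\sum_ne^{-\lambda'n}\E M_n(\theta')=\hat{\mathsf n}+\hat{\mathsf l}\,\hat{\mathsf r}\sum_{k\ge0}\hat{\mathsf f}^{\,k}.
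\end{equation}
The left side is finite for $\theta'=\theta$ and $\lambda'>\lambda$. By monotone convergence,
\begin{equation}\label{sub}
\hat{\mathsf f}(\theta,\lambda)\le1 .
\end{equation}

\subsection{The mass gap}
A \emph{crossing} is a path whose first vertex is strictly lower, and whose last vertex is strictly higher, than all its other vertices. Its \emph{height} is the difference of these two levels. For large $M$, call a crossing \emph{$M$-free} if it has no junction whose level is more than $M$ away from the levels of both ends. Whether such a junction is present depends only on edges between the two end levels. Indeed, the level conditions for a vertex near either end level hold or fail regardless of whether it is a tip.

\begin{lemma}\label{cross}
Among paths starting from a given vertex $x$:
\begin{itemize}
\item[(a)] the crossings with height in $[t,t+1]$ have mass at most $C$, for every $t$;
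\item[(b)] the $M$-free crossings have mass at most $CM$;
\item[(c)] the paths that stay at or below level $h(x)+t$ have mass at most $C(t+1)$, for $t\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend a crossing from $x$ to $y$ by straight segments from $x_-=x-(2\kappa+1)e_1$ to $x$ and from $y$ to $y_+=y+2\kappa e_1$. Open these segments, and impose $\mathcal J_{x_-}$ and $\mathcal J_{y_+}$.

This alters a bounded number of edges. Each has both endpoints at level at most $h(x)$, or both at level at least $h(y)$. So none touches an interior vertex of the crossing. As $x$ is visited only once, the weight changes by a bounded factor.

The extended path is a concatenation of pieces, and it determines the crossing. By \eqref{sub}, the pieces form a sub-probability law whose steps raise the level by at least $1$. This gives (a). An $M$-free crossing yields at most $CM$ pieces, which gives (b).

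For (c), cut the path when it first attains its maximal level, and at the last time up to then at which its level is at most $h(x)$. The middle part is a crossing or is trivial. The two outer parts do not raise the level. So in every configuration, those of duration $n$ between given endpoints $y,y'$ weigh at most $e^{-\lambda n}1\{|y-y'|\le n\}$. This bound is summable over $n$ and $y'$, and (c) follows from (a).
\end{proof}

\begin{prop}\label{gap}
For some $c>0$, the paths from $0$ of duration $n$ without junctions have mass at most $Ce^{-cn}$.
\end{prop}

\begin{proof}
Paths of duration $n$ that stay below level $\lambda n/(2|\theta|)$ weigh at most $e^{-\lambda n/2}$ in total. So it suffices to show that the paths without junctions whose maximal level lies in $[H,H+1)$ have mass at most $Ce^{-cH}$, for integers $H\ge1$.

For $j\in\{0,\dots,H\}$, let $\mathcal T_j$ be the time interval from the first visit to a level $\ge j-3$ until the last visit to a level $\le j+3$. Write $|\mathcal T_j|$ for its duration. Both endpoints are nondecreasing in $j$. If $\mathcal T_j$ and $\mathcal T_{j'}$ meet, their intersection has duration at least $|j-j'|-6$. So $\mathcal T_j$ meets at most $2|\mathcal T_j|+13$ of the intervals.

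Suppose $j_1<\dots<j_k$ have disjoint intervals, and cut the path at their endpoints. We obtain three kinds of part.
\begin{itemize}
\item The $k$ parts $\gamma|_{\mathcal T_{j_i}}$ raise the level by at most $6$. In every configuration, those of duration $m$ from $y$ to $y'$ weigh at most $e^{6|\theta|-\lambda m}1\{|y-y'|\le m\}$.
\item Between $\mathcal T_{j_i}$ and $\mathcal T_{j_{i+1}}$ lies a crossing whose height is within $1$ of $j_{i+1}-j_i-5$. Its weight depends on edges with level in $(j_i+1,j_{i+1}-1)$.
\item The first and last parts depend on edges below level $j_1-1$ and above level $j_k+1$, respectively. Each has mass at most $CH$ by Lemma \ref{cross}(c).
\end{itemize}
Once the parts of the first kind are replaced by their deterministic bound, the remaining factors are independent, so their masses multiply. Call $j$ \emph{long} if $|\mathcal T_j|>M$ and \emph{short} otherwise, where $M\ge13$ is large.

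\emph{Paths with at least $H/2$ long levels.} A maximal family of disjoint long intervals meets every long interval. Its total duration is therefore at least $H/6$. Insert a factor $e^{\lambda|\mathcal T_j|/2}$ for each member of the family. Each member still contributes at most $Ce^{-\lambda M/4}$. Summing over all families and using Lemma \ref{cross}(a), we bound the mass by
\[
CH^2\big(1+Ce^{-\lambda M/4}\big)^{H+1}e^{-\lambda H/12}.
\]
Here $C$ does not depend on $M$. Fix $M$ so large that this bound decays exponentially.

\emph{Paths without junctions and with at least $H/2$ short levels.} Such a path has $H_1=\lfloor H/(2M+14)\rfloor$ short levels at mutual distances greater than $M+6$, and their intervals are disjoint. Cut at any $k\ge1$ of them. During a short interval $\mathcal T_j$ the path stays within $M+3$ of level $j$. So each resulting crossing is $(M+C)$-free, since otherwise the whole path would have a junction.

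Let $\mathfrak m$ be the mass of the paths in this case. Sum over all choices of $j_1<\dots<j_k$. The height of each crossing determines $j_{i+1}-j_i$ up to a bounded number of choices, so Lemma \ref{cross}(b) gives
\[
\binom{H_1}{k}\mathfrak m\le CH^3C_M^k .
\]
Take $k=\lfloor H_1/(eC_M)\rfloor$. Then $\binom{H_1}k\ge(eC_M)^k$, and so $\mathfrak m\le CH^3e^{-k}$.
\end{proof}

\begin{cor}\label{annealed}
We have $\hat{\mathsf f}(\theta,\lambda)=1$, and the durations in $\mathsf l,\mathsf f,\mathsf r$ have exponential tails. The function $\lambda(\cdot)$ is real analytic near $\theta$, and $\frac1n\log\E_0M_n(\theta)\to\lambda(\theta)$.
\end{cor}

\begin{proof}
Complete the half patterns at the ends of a path counted by $\mathsf l$, $\mathsf f$ or $\mathsf r$. This costs a constant factor and leaves a path without junctions. Proposition \ref{gap} gives the tails, and it shows that $\hat{\mathsf n},\hat{\mathsf l},\hat{\mathsf f},\hat{\mathsf r}$ are analytic near $(\theta,\lambda)$.

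If $\hat{\mathsf f}(\theta,\lambda)<1$, then \eqref{ren2} would be finite for $\theta'=\theta$ and some $\lambda'<\lambda$. This contradicts the definition of $\lambda$. By \eqref{ren2}, $\lambda(\theta')$ is then the solution of $\hat{\mathsf f}(\theta',\lambda')=1$ for $\theta'$ near $\theta$. It is analytic by the implicit function theorem, since $\partial_{\lambda'}\hat{\mathsf f}<0$.

Finally let $\lambda'<\lambda$, so that $\hat{\mathsf f}(\theta,\lambda')>1$. This remains true for the pieces of duration at most some $n_1$. Concatenations of $k$ such pieces have exponentially large mass and at most $kn_1$ possible durations. Hence, for some $k$ and $n_0$, the concatenations of $k$ pieces with total duration $n_0$ have mass at least $1$ at $(\theta,\lambda')$. Concatenate $m$ of these, starting at $0$.

By (P2) and the FKG inequality, with positive probability $\mathcal J_0^-$ occurs and $0$ is joined to infinity by edges of negative level. This event is independent of the pieces, and so is the half pattern $\mathcal J^+$ at their endpoint. Thus $\E_0M_{mn_0}(\theta)\ge ce^{\lambda'mn_0}$. Since $M_{n+1}\ge e^{-|\theta|}M_n$, we get $\liminf\frac1n\log\E_0M_n(\theta)\ge\lambda'$. The upper bound is clear.
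\end{proof}

\section{Strict inequality in dimensions two and three}\label{sec5}

We keep the notation of Section \ref{sec4} and assume $d\le3$.

\begin{prop}\label{frac}
For some $c>0$ we have $\E\big[(e^{-\lambda n}M_n(\theta))^{1/2}\big]\le Ce^{-cn}$.
\end{prop}

Let $(Y_k)$ be the random walk with step law $\E\mathsf f(0,\cdot)$. Its steps have exponential tails and raise the level by at least $1$. Let $\mathbf u$ be their mean.

Let $\mathcal Z_n(x,y)$ be the total weight of the concatenations of $n$ pieces from $x$ to $y$. Let $\Q_x$ be the probability measure proportional to $\P(d\omega)W(\gamma)$ on the concatenations $\gamma$ of $n$ pieces from $x$, with the full patterns imposed at both ends. Under $\Q_x$ the pieces are i.i.d.\ up to translation, and their endpoints $Y_0=x,Y_1,\dots,Y_n$ form the above walk. If $g$ depends only on the edges with level in $[h(x),h(y))$, then
\begin{equation}\label{spine}
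\E[g\,\mathcal Z_n(x,y)]=\Q_x[g;Y_n=y].
\end{equation}

\subsection{The switches are biased along the path}
Put $\xi_y=p-1\{\text{the switch of $y$ is open}\}$ if $y$ is active, and $\xi_y=0$ otherwise. The \emph{reduced path} is obtained from $\gamma$ by deleting all excursions to tips. Let $\mathcal G$ be the $\sigma$-field generated by the active set, the edges that are not switches, and the reduced path.

\begin{lemma}\label{bias}
Under $\Q_x$ and given $\mathcal G$, the variables $\xi_y$ are independent. Their means $\mu_y$ vanish unless $y$ is active and visited, and in that case $\mu_y\ge c_0>0$.
\end{lemma}

\begin{proof}
The junctions are unaffected by flipping switches and by inserting or deleting excursions to tips. This is why tips were exempted in their definition. So we may sum freely over these excursions.

Let $y$ be active, with $D$ open edges other than its switch. Each departure of the reduced path from $y$ contributes $1/D$ if the switch is closed. If the switch is open, it contributes
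\[
\sum_{i\ge0}\Big(\frac{e^{-2\lambda}}{D+1}\Big)^i\frac1{D+1}=\frac1{D+1-e^{-2\lambda}} .
\]
The ratio of the second quantity to the first is at most $2d/(2d+1-e^{-2\lambda})<1$. The conditional law is therefore a product measure, in which each visit to $y$ multiplies the odds that its switch is open by this ratio.
\end{proof}

Let $U(y)=\sum_{k\ge1}P(Y_k-Y_0=y)$, which is at most $1$. Then
\begin{equation}\label{diverge}
\sum_yU(y)^2=\infty .
\end{equation}
Indeed, the set of vertices within distance $C\sqrt t$ of the segment $[t,2t]\mathbf u$ carries $U$-mass at least $t/2$, by Chebyshev's inequality. It has at most $Ct^{(d+1)/2}\le Ct^2$ points, so it contributes at least $c$ to the sum. These sets are disjoint for $t=4^i$ with $i$ large.

\subsection{Change of measure}
We choose, in this order, constants $R$, $\delta$, $R'$, a finite set $A$, and a large perfect square $n$. For $b\in\Z^d$ let $B_b=\sqrt n\,(b+[0,1)^d)$. Call a pair $(b,b')$ \emph{typical} if $|b'-b-\sqrt n\,\mathbf u|\le R$.

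The moment of order $2d+2$ of $(Y_n-Y_0-n\mathbf u)/\sqrt n$ is bounded. So we can fix $R$ such that, for all $n$ and $b$,
\begin{equation}\label{atyp}
\sum_{b':\,(b,b')\text{ not typical}}\ \sup_{x\in B_b}\Q_x(Y_n\in B_{b'})^{1/2}\le\tfrac14 .
\end{equation}
Fix $\delta>0$ with $(2R+1)^d\sqrt{8\delta}\le1/4$.

Let $\mathcal R_b$ be the set of vertices within distance $R'\sqrt n$ of the segment $\sqrt n\,b+[n/3,2n/3]\mathbf u$. By Kolmogorov's inequality we can fix $R'$ such that, for all $x\in B_b$,
\begin{equation}\label{tube}
\Q_x\big(Y_k^*\in\mathcal R_b\text{ for all }k\in[n/3,2n/3]\big)\ge1-\delta .
\end{equation}
Since $d\le3$, we have $|\mathcal R_b|\le C_{R'}n^2$. Put $V=U1_A$ and
\[
\Xi_b=\sum_{y\in\mathcal R_b}\sum_{y'}V(y'-y)\xi_y\xi_{y'},\qquad t=\tfrac18c_0^2\,n\|V\|_2^2,\qquad
g_b=\begin{cases}\delta,&\Xi_b>t,\\1,&\Xi_b\le t.\end{cases}
\]

\begin{lemma}\label{test}
For a suitable $A$ and all large $n$, we have $\E g_b^{-1}\le2$ and $\Q_xg_b\le4\delta$ for all $x\in B_b$.
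\end{lemma}

\begin{proof}
The support of $V$ lies in $\{h>0\}$. So $\Xi_b$ has no diagonal terms, and each unordered pair occurs at most once. Under $\P$ it is centred, with variance at most $|\mathcal R_b|\,\|V\|_2^2$. Hence $\P(\Xi_b>t)\le C_{R'}/\|V\|_2^2$.

Under $\Q_x$ the vertices $Y_k^*$ with $k<n$ are distinct, active and visited. On the event in \eqref{tube}, Lemma \ref{bias} gives
\[
\Q_x[\Xi_b\mid\mathcal G]\ge c_0^2\sum_{n/3\le k\le2n/3}\ \sum_{k<i<n}V(Y_i-Y_k).
\]
The inner sum is a bounded function of boundedly many increments, and its mean is $\sum_yV(y)U(y)=\|V\|_2^2$. By the law of large numbers, the right side exceeds $2t$ with probability $1-o(1)$.

Now write $\xi=\mu+(\xi-\mu)$. The conditional variance of $\Xi_b$ splits into a quadratic and a linear part, and by Young's inequality it is at most
\[
|\mathcal R_b|\,\|V\|_2^2+4\|V\|_1^2\sum_y\mu_y^2\le C_{R'}n^2\|V\|_2^2+4\|V\|_1^2|\gamma| .
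\]
Since $\Q_x|\gamma|\le Cn$, Chebyshev's inequality gives
\[
\Q_x(\Xi_b\le t)\le\delta+C_{R'}/\|V\|_2^2+o(1).
\]
By \eqref{diverge} we can choose $A$ to make $\|V\|_2$ as large as we wish. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{frac}]
Fix $n$ as in Lemma \ref{test}. Let $\mathsf r_k(x)$ be the total weight of $k$ pieces from $x$ followed by a final factor $\mathsf r$. Its mean is $\hat{\mathsf r}$. Write $k=mn+k'$ with $0\le k'<n$, and let $x=x_0\in B_{b_0}$. Then $\mathsf r_k(x)$ is the sum, over all sequences $\mathbf b=(b_1,\dots,b_m)$, of
\[
\mathcal Z_{\mathbf b}=\sum_{x_i\in B_{b_i}}\ \prod_{i=1}^m\mathcal Z_n(x_{i-1},x_i)\cdot\mathsf r_{k'}(x_m).
\]

Let $g$ be the product of the $g_{b_{i-1}}$ over those $i$ for which $(b_{i-1},b_i)$ is typical. For large $n$, each such factor depends only on edges whose levels lie strictly above $B_{b_{i-1}}$ and strictly below $B_{b_i}$. If $\mathcal Z_{\mathbf b}$ is not identically zero, the boxes contain points of increasing level, so these sets of edges are disjoint. The factors of $g$ are then independent.

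By the Cauchy--Schwarz inequality, \eqref{spine} and Lemma \ref{test},
\[
\E\mathcal Z_{\mathbf b}^{1/2}\le(\E g^{-1})^{1/2}\big(\E[g\mathcal Z_{\mathbf b}]\big)^{1/2}\le\hat{\mathsf r}^{1/2}\prod_{i=1}^mw(b_{i-1},b_i).
\]
Here $w(b,b')=\sqrt{8\delta}$ for typical pairs, and otherwise $w(b,b')$ is the summand in \eqref{atyp}. Our choices give $\sum_{b'}w(b,b')\le1/2$. By subadditivity of the square root, $\E\,\mathsf r_k(x)^{1/2}\le C2^{-m}\le Ce^{-ck}$.

By the exponential tails, $\sum_x(\E\mathsf l(x))^{1/2}<\infty$. So \eqref{pieces} shows that the total weight $\mathsf W_k$ of the paths from $0$ with exactly $k$ junctions satisfies $\E\mathsf W_k^{1/2}\le Ce^{-ck}$.

Finally, consider the paths of a given duration $n'$. By Proposition \ref{gap} and Corollary \ref{annealed}, those with fewer than $\eps n'$ junctions have mass at most $C^{\eps n'+1}e^{-cn'}$. The others weigh at most $\sum_{k\ge\eps n'}\mathsf W_k$. Taking $\eps$ small completes the proof.
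\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB}, \ref{thmC} and Corollary \ref{corD}}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Corollary \ref{annealed}, $\Lambda_a$ exists, equals $\lambda$, and is analytic away from $0$. By Proposition \ref{small}(i) it is $C^2$ at $0$ with the stated derivatives. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} gives the LDP. Considering a straight open path along an axis shows that
\begin{equation}\label{straight}
|\theta|_\infty-\log(2d/p)\le\Lambda_a(\theta)\le|\theta|_\infty ,
\end{equation}
and this identifies the domain of $I_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Markov's inequality and the Borel--Cantelli lemma give $\Lambda_q\le\lambda$. Suppose $\Lambda_q(\theta)<\lambda(\theta)$ for a small $\theta\ne0$. Then $(t-\lambda(\theta))A_t\to0$ a.s.\ on $\{0\in\Ci\}$ as $t\downarrow\lambda(\theta)$. The same holds on the complement, where $M_n(\theta)$ is bounded in $n$. This contradicts Proposition \ref{small}(ii), since a family bounded in $L^2$ is uniformly integrable. Thus $\Lambda_q=\Lambda_a$ on a ball $\{|\theta|<\theta_0\}$.

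Decrease $\theta_0$ so that $\nabla^2\Lambda_a$ is positive definite on this ball. Then $\nabla\Lambda_a$ maps the ball diffeomorphically onto a neighbourhood of $0$, and analytically away from $0$. For $v=\nabla\Lambda_a(\theta)$, convexity shows that both Legendre transforms are attained at $\theta$. Hence $I_q(v)=I_a(v)$ and $\nabla I_q(v)=\theta$. The regularity statements follow from the inverse function theorem.

A path of duration $n$ ending in $\{x_1\ge(1-\eps)n\}$ has at most $\eps n$ steps other than $e_1$, and it uses at least $(1-\eps)n$ distinct edges. Since $p<1$, the expected number of such open paths from $0$ decays exponentially when $\eps$ is small. Thus $I_q=\infty$ on $\{v_1>1-\eps\}$, whereas $I_a$ is finite on $\{|v|_1\le1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Proposition \ref{frac}, Markov's inequality and the Borel--Cantelli lemma give $\Lambda_q(\theta)<\lambda(\theta)=\Lambda_a(\theta)$ for every $\theta\ne0$.

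Let $0<|v|_1<1$. By \eqref{straight}, the function $\theta\cdot v-\Lambda_a(\theta)$ attains its maximum at some $\theta$. There $\nabla\Lambda_a(\theta)=v$, so $\theta\ne0$. Therefore
\[
I_q(v)\ge\theta\cdot v-\Lambda_q(\theta)>\theta\cdot v-\Lambda_a(\theta)=I_a(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Let $\mathcal L$ be the bounded operator on $L^2(\P_0)$ given by the left side of \eqref{eigen}. Then $\mathcal LA_t=e^t(A_t-1)$. Let $\Psi_\theta\ge0$ be a weak limit point of $(t-\lambda(\theta))A_t$ in $L^2(\P_0)$ as $t\downarrow\lambda(\theta)=\Lambda_q(\theta)$. It satisfies \eqref{eigen}. Its mean is positive by Proposition \ref{small}(ii), because finite clusters contribute nothing in the limit.

By \eqref{eigen}, $\Psi_\theta(\tau_e\omega)\le C\Psi_\theta(\omega)$ whenever $\{0,e\}$ is open, and symmetrically. So $\Psi_\theta(\tau_x\omega)$ vanishes either for all $x\in\Ci$ or for none. By ergodicity, $\Psi_\theta>0$ $\P_0$-a.s.

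The function $D_0\Psi_\theta\Psi_{-\theta}$ is integrable. It is an invariant density for $\tilde\pi$. Indeed, by \eqref{eigen} for $-\theta$ and the symmetry $\Lambda_q(-\theta)=\Lambda_q(\theta)$,
\[
\sum_{e:\,\{0,-e\}\text{ open}}e^{\theta\cdot e-\Lambda_q(\theta)}\,\Psi_{-\theta}(\tau_{-e}\omega)\,\Psi_\theta(\omega)=D_0\Psi_{-\theta}(\omega)\Psi_\theta(\omega).
\]

The increments of $\log\Psi_\theta$ along the resulting stationary chain are bounded. They have mean zero, as one sees by truncating $\log\Psi_\theta$ and using dominated convergence. Hence $\mathfrak I=\theta\cdot\mathsf v-\Lambda_q(\theta)$, so the pair attains the supremum in \eqref{var}. Applying \eqref{var} at other values of $\theta$ shows that $\mathsf v$ is a subgradient of $\Lambda_q$ at $\theta$. Thus $\mathsf v=\nabla\Lambda_q(\theta)$ and $\mathfrak I=I_q(\mathsf v)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} M. T. Barlow, Random walks on supercritical percolation clusters, \emph{Ann. Probab.} 32 (2004), 3024--3084.
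\bibitem{BH} M. T. Barlow and B. M. Hambly, Parabolic Harnack inequality and local limit theorem for percolation clusters, \emph{Electron. J. Probab.} 14 (2009), 1--27.
\bibitem{BMRS} R. Bazaes, C. Mukherjee, A. F. Ram\'irez and S. Saglietti, Quenched and averaged large deviations for random walks in random environments: the impact of disorder, arXiv:1906.05328.
\bibitem{BMO} N. Berger, C. Mukherjee and K. Okamura, Quenched large deviations for simple random walks on percolation clusters including long-range correlations, arXiv:1612.01393.
\bibitem{Ca} T. K. Carne, A transmutation formula for Markov chains, \emph{Bull. Sci. Math.} 109 (1985), 399--405.
\bibitem{CC} J. T. Chayes and L. Chayes, Ornstein--Zernike behavior for self-avoiding walks at all noncritical temperatures, \emph{Comm. Math. Phys.} 105 (1986).
\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
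\bibitem{Fl} M. Flury, Coincidence of Lyapunov exponents for random walks in weak random potentials, \emph{Ann. Probab.} 36 (2008).
\bibitem{GMP} N. Gantert, P. Mathieu and A. Piatnitski, Einstein relation for reversible diffusions in a random environment, \emph{Comm. Pure Appl. Math.} 65 (2012).
\bibitem{Gr} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.
\bibitem{HH} R. van der Hofstad and M. Holmes, An expansion for self-interacting random walks, \emph{Braz. J. Probab. Stat.} 26 (2012).
\bibitem{IV} D. Ioffe and Y. Velenik, Crossing random walks and stretched polymers at weak disorder, \emph{Ann. Probab.} 40 (2012).
\bibitem{Ku} N. Kubota, Large deviations for simple random walk on supercritical percolation clusters, \emph{Kodai Math. J.} 35 (2012).
\bibitem{La} H. Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, \emph{Comm. Math. Phys.} 294 (2010).
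\bibitem{Si} Ya. G. Sinai, A remark concerning random walks with random potentials, \emph{Fund. Math.} 147 (1995).
\bibitem{Sz} A.-S. Sznitman, On the anisotropic walk on the supercritical percolation cluster, \emph{Comm. Math. Phys.} 240 (2003).
\bibitem{Yi} A. Yilmaz, Equality of averaged and quenched large deviations for random walks in random environments in dimensions four and higher, \emph{Probab. Theory Related Fields} 149 (2011).
\bibitem{YZ} A. Yilmaz and O. Zeitouni, Differing averaged and quenched large deviations for random walks in random environments in dimensions two and three, \emph{Comm. Math. Phys.} 300 (2010).
\bibitem{Zy1} N. Zygouras, Lyapounov norms for random walks in low disorder and dimension greater than three, \emph{Probab. Theory Related Fields} 143 (2009).
\bibitem{Zy2} N. Zygouras, Strong disorder in semidirected random polymers, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013).
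\end{thebibliography}

\end{document}
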